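\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposi}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Tt}{\mathcal T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Block entropy, decay of eigenfunctions and the point spectrum of finitely valued Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a single Jacobi matrix in $\ell^2(\NN)$ whose coefficients take finitely many values. We show that it has a rapidly decaying generalized eigenfunction at almost every energy as soon as the empirical entropy of its blocks of length $L$ is at least a constant times $\log L$, over a sufficiently long range of $L$. The spectrum is then pure point for almost every boundary condition. No randomness, convergence of frequencies, barriers or large coupling are assumed. An example shows that a long range of scales is needed.

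As an application, the discrete Schr\"odinger operators whose potential is the M\"obius function, the Liouville function or the indicator function of the primes have pure point spectrum, for every non-zero coupling constant and almost every boundary condition.
\end{abstract}

\section{Introduction}

A half-line Jacobi matrix has pure point spectrum for almost every boundary condition if it has a square-summable generalized eigenfunction at almost every energy. For random coefficients such solutions come from ergodic theory. For one given sequence of coefficients, the main general tool has been the barrier criterion of Kirsch, Molchanov and Pastur \cite{KMP}. It was developed in \cite{Stolz}, and Janas, Naboko and Stolz \cite{JNS} extended it to unbounded Jacobi matrices and used it to produce a mobility edge. The criterion requires long stretches on which the matrix agrees with an operator that has a spectral gap at the given energy. One expects much more: a sufficiently irregular sequence should localize by interference, at any coupling, whether or not it contains barriers.

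We prove such a statement for coefficients that take finitely many values. For this class Kotani \cite{Kotani} showed that every aperiodic ergodic process has a positive Lyapunov exponent at almost every energy. Remling \cite{Remling} showed that an individual sequence has no absolutely continuous spectrum unless it is eventually periodic. Remling's theorem leaves the type of the singular spectrum open, and both types occur: Bernoulli potentials give point spectrum \cite{CKM}, while sparse potentials give singular continuous spectrum \cite{Pearson,SS}.

Kotani's theorem can be applied to limit points of the empirical measures of an individual sequence, and this gives growth of the transfer matrices along subsequences, see Kr\"uger \cite{Kr1}. For the M\"obius function, Bourgain \cite{Bourgain} answered a question of Sarnak by proving that the upper Lyapunov exponent is positive at almost every energy. Growth along a subsequence does not produce a square-summable solution, however. As far as we know, pure point spectrum has not been established for the M\"obius function, for the Liouville function, or for the primes, which were studied numerically in \cite{dOP}.

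Our results are stated in Section~\ref{sec2}. Theorem~\ref{thm1} is a quantitative form of Kotani's theorem for a single finite sequence. It derives an exponential bound for the Weyl solution, outside a small set of energies, from a logarithmic lower bound on block entropies. Our main result, Theorem~\ref{thm2}, turns this into a criterion for pure point spectrum. The proofs are given in Sections~\ref{sec3} and \ref{sec4}. Section~\ref{sec5} shows that the criterion fails if its range of scales is too short, and Section~\ref{sec6} treats the arithmetic sequences named above.

The proof uses several known ideas. That nearly reflectionless coefficients can be predicted from their past goes back to Kotani and Remling. Our comparison of left and right Weyl functions is a quantitative version of the one by Breimesser and Pearson \cite{BP}. Weak $L^1$ bounds on Green functions are familiar from \cite{AM}, and resonances were controlled without independence, by removing energies, in \cite{Kr2}. The main new step is Lemma~\ref{lemscales}. If a word transmits waves on a set of energies of measure $\delta$, then, seen from any of its sites, it is predictable on all but a bounded number of length scales. The bound depends on $\delta$, but not on the shape of the set or the length of the word. It follows that there are only polynomially many such words of each length.

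\section{Decay bounds for the Weyl solution}\label{sec2}

Let $\Aa\subset(0,\infty)\times\RR$ be a finite set, whose elements we call letters. Given letters $\omega_n=(a_n,b_n)$, $n\in\NN$, define $J$ in $\ell^2(\NN)$ by
\[
(Ju)(n)=a_{n-1}u(n-1)+b_nu(n)+a_nu(n+1),\qquad u(0)=0,\quad a_0=1 .
\]
A change of boundary condition gives $J_t=J+t\langle\cdot,e_1\rangle e_1$, $t\in\RR$. Fix $a_*\ge1$ with $a_*^{-1}\le a\le a_*$ for all letters $(a,b)$. Fix also a compact interval $I$ that contains the spectra of all such $J$. Constants $C,c>0$ depend only on $\Aa$ unless stated otherwise. We write $|\cdot|$ for Lebesgue measure and for cardinality, and $\log_k$, $\exp_k$ for the $k$-fold iterates of $\log$ and $\exp$.

For almost every $E\in\RR$ the Weyl solution
\[
\psi(n,E)=\lim_{y\downarrow0}\langle (J-E-iy)^{-1}e_1,e_n\rangle,\quad n\in\NN,\qquad \psi(0,E)=-1,
\]
exists and solves the difference equation at all $n\in\NN$. Put $\Psi_n=(\psi(n+1),a_n\psi(n))\in\CC^2\setminus\{0\}$.

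Given $N$, we call the words $\omega_{n+1}\cdots\omega_{n+L}$, $0\le n<N$, the \emph{windows} of length $L$. Let $\pi(w)$ be the proportion of these $N$ windows that equal $w$. The empirical block entropy is
\[
H_N(L)=-\sum_{w\in\Aa^L}\pi(w)\log\pi(w).
\]
It is nondecreasing in $L$ and at most $\log N$. Our hypothesis is that, for some $\kappa\in(0,1]$ and integers $2\le L_-\le L_+$,
\begin{equation}\label{ent}
H_N(L)\ge\kappa\log L\qquad\text{for } L_-\le L\le L_+ .
\end{equation}

\begin{theo}\label{thm1}
There is a constant $C_\kappa$, depending only on $\kappa$ and $\Aa$, with the following property. Let $0<\delta\le1$, and suppose that \eqref{ent} holds with $L_+\le\sqrt N$ and
$\log L_+\ge\exp_3(C_\kappa/\delta)\log L_-$. Then
\begin{equation}\label{decay}
\|\Psi_N(E)\|\le \exp(-N/L_+^2)\,\|\Psi_0(E)\|
\end{equation}
for all $E\in I$ outside a set of measure at most $\delta$.
\end{theo}

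\begin{theo}\label{thm2}
Suppose that there are $\kappa\in(0,1]$ and $k\in\NN$ such that, for every sufficiently large $N$, \eqref{ent} holds for some $L_\pm=L_\pm(N)$ with
\begin{equation}\label{range}
\log L_+\ge (\log_kN)\log L_- .
\end{equation}
Then:

(a) For almost every $E\in\RR$ one has $\psi(n,E)=O(\exp(-(\log n)^p))$ for every $p$.

(b) For almost every $t\in\RR$ the spectrum of $J_t$ is pure point, and every eigenfunction obeys the bounds in (a).
\end{theo}

The hypothesis holds, for example, if $H_N(L)\ge\kappa\log L$ for $L_0\le L\le\log\log N$ and all large $N$. By monotonicity it also holds if $H_N(L)\ge(\log_kN)\log L$ for a single length $L=L(N)\ge2$. The frequencies $\pi(w)$ need not converge as $N\to\infty$.

One cannot replace ``almost every $t$'' by ``every $t$'' in (b). Indeed, for a dense $G_\delta$ set of $t$ the operator $J_t$ has no eigenvalues in $\sigma(J)$ \cite{Gordon,dRMS}.

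Condition \eqref{ent} follows from a mild form of aperiodicity. If $P<L$, two occurrences of a word of length $L$ with no period $\le P$ are more than $P$ sites apart. If also $P\le N$, such a word has $\pi(w)\le2/P$. Hence
\begin{equation}\label{aper}
H_N(L)\ge\theta\log(P/2)
\end{equation}
whenever $2\le P\le N$, $P<L$, and at least $\theta N$ windows of length $L$ have no period $\le P$.

\section{Proof of Theorem~\ref{thm1}}\label{sec3}

Throughout this section $0<\delta\le1$, and $A\subset I$ is a fixed measurable set with $|A|=\delta$.

\subsection{Transparent words}

To a letter $(a,b)$ we associate the matrix
$\frac1a\left(\begin{smallmatrix}E-b&-1\\ a^2&0\end{smallmatrix}\right)$,
which has determinant one. For a word $w$, let $T_w(E)$ be the product of the matrices of its letters, the first letter acting first. If $u$ solves the difference equation and $U_n=(u(n+1),a_nu(n))$, then $U_n=T_{\omega_{k+1}\cdots\omega_n}U_k$.

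\begin{lemma}\label{lemweak}
For $0\le k<n$ let $Y_{k,n}=\|T_{\omega_{k+1}\cdots\omega_n}\|\,\|\Psi_n\|/\|\Psi_k\|$. Then
\[
|\{E\in I: Y_{k,n}(E)>s\}|\le C/s\qquad\text{for all } s>0 .
\]
\end{lemma}

\begin{proof}
For $n=k+1$ we have $Y_{k,n}\le C$ on $I$, so let $n\ge k+2$. The columns of the transfer matrix are the vectors $U_n$ of the two solutions with $U_k=(1,0)$ and $U_k=(0,1)$. Each of these solutions $u$ vanishes at some $l\in\{k,k+1\}$, and its Wronskian $W$ with $\psi$ satisfies $|W|\le\|\Psi_k\|$.

Let $G$ be the Green function, at $E+i0$, of the restriction of $J$ to $[l+1,\infty)$. Then $|u(i)\psi(j)|=|W||G(i,j)|$ for $l<i\le j$. Also $|u(n+1)\psi(n)|\le|u(n)\psi(n+1)|+|W|/a_n$. Thus
\[
\|U_n\|\,\|\Psi_n\|\le C\|\Psi_k\|\Big(1+\sum_{n\le i\le j\le n+1}|G(i,j)|\Big).
\]
Each $G(i,j)$ is the boundary value of the Cauchy transform of a measure of total variation at most one. The claim follows from Kolmogorov's weak $L^1$ inequality.
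\end{proof}

Integrating this bound, we find $C_1\ge e$ such that
\begin{equation}\label{Gamma}
\frac1\delta\int_A\log^+Y_{k,n}\,dE\le\Gamma:=\log(C_1/\delta).
\end{equation}
Call a word $v$ \emph{opaque} if $\delta^{-1}\int_A\log\|T_v(E)\|\,dE>3\Gamma$. Call a word \emph{transparent} if none of its subwords (of consecutive letters) is opaque. Subwords of transparent words are transparent.

\begin{lemma}\label{lemwindows}
Suppose that $R\ge0$ and $\|\Psi_N\|\ge e^{-R}\|\Psi_0\|$ on $A$. Then, for every $L$, all but at most $(R+2)L$ of the $N$ windows of length $L$ are transparent.
\end{lemma}

\begin{proof}
Put $n_0=0$. Let $n_i$ be the least $n\le N$ such that $\omega_{n_{i-1}+1}\cdots\omega_n$ contains an opaque subword, and stop at $n_m$ when there is no further such $n$. This divides $[1,N]$ into at most $2m+1$ intervals, $m$ of which carry opaque words. On each interval $[k+1,n]$ write
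\[
\log(\|\Psi_n\|/\|\Psi_k\|)=\log Y_{k,n}-\log\|T_{\omega_{k+1}\cdots\omega_n}\| .
\]
Sum these identities, average over $A$, and use \eqref{Gamma} and $\|T\|\ge1$. This gives $-R\le(2m+1)\Gamma-3m\Gamma$, so $m\le R+1$. A window inside $[1,N]$ that contains none of $n_1,\dots,n_m$ is transparent by construction. There are at most $(m+1)L$ other windows.
\end{proof}

\subsection{Weyl functions of a word}

Let $w$ be a word with letters $(a_n,b_n)$, $1\le n\le L$. We add two absorbing sites by setting $b_0=b_{L+1}=-i$ and $a_0=1$. The bond between the sites $n$ and $n+1$, $0\le n\le L$, is called the \emph{cut} $n$. For $z=x+iy$, $y\ge0$, define
\begin{equation}\label{rec}
\begin{aligned}
M^+_L&=\frac{-a_L}{z+i},& M^+_{n-1}&=\frac{-a_{n-1}}{z-b_n+a_nM_n^+},\\
M^-_0&=\frac{-a_0}{z+i},& M^-_{n}&=\frac{-a_{n}}{z-b_n+a_{n-1}M_{n-1}^-}.
\end{aligned}
\end{equation}
These are rational functions of $z$ with values in the open upper half-plane $\CC_+$, and $|M_n^\pm|\le a_*/y$. Reversing the order of the sites interchanges $M^+$ and $M^-$.

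Let $u^\pm$ be non-zero sequences with $u^+(n+1)=-M_n^+u^+(n)$ and $u^-(n)=-M_n^-u^-(n+1)$. They solve the difference equation at the sites $1,\dots,L$. Their currents
\[
j_n^+=a_n|u^+(n)|^2\im M_n^+,\qquad j_n^-=a_n|u^-(n+1)|^2\im M_n^-
\]
are positive, and Green's identity gives
\begin{equation}\label{current}
j_{n-1}^+-j_n^+=y|u^+(n)|^2,\qquad j_n^--j_{n-1}^-=y|u^-(n)|^2 .
\end{equation}
Their Wronskian $W=a_nu^-(n+1)u^+(n)(1-M_n^+M_n^-)$ does not depend on $n$.

Let $\rho(p,q)=|p-q|/|p-\bar q|$ be the pseudo-hyperbolic metric on $\CC_+$. It is invariant under $p\mapsto1/\bar p$. After a conformal map onto the unit disc it becomes $|p-q|/|1-\bar pq|$, which is at least $|p-q|/2$. The \emph{reflection coefficient} at the cut $n$ is
\[
r_n=\rho\big(M_n^+,1/\overline{M_n^-}\big).
\]
It is symmetric in $M^+$ and $M^-$, since
\begin{equation}\label{refl}
1-r_n^2=\frac{4\im M_n^+\im M_n^-}{|1-M_n^+M_n^-|^2}=\frac{4j_n^+j_n^-}{|W|^2}.
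\end{equation}
These identities use only the recursions. They therefore remain valid to the right of a cut $o$ if $M^-$ is restarted at $o$ from any value in $\CC_+$.

\begin{lemma}\label{lemmemory}
Let $\ell\ge2$ and $y>0$. Suppose that $M_n^-$ and $\tilde M_n^-$ arise by \eqref{rec} from arbitrary values in $\CC_+$ at the cut $n-\ell$, using the same letters at the sites $n-\ell+1,\dots,n$. The weights $a_{n-\ell}$ may differ. Then $\rho(M_n^-,\tilde M_n^-)\le 2a_*/(y\ell)$.
\end{lemma}

\begin{proof}
Let $u,\tilde u$ be the corresponding solutions and $j,\tilde j$ their currents at the cut $n$. Take norms over the sites $n-\ell+1,\dots,n$. By \eqref{current}, $j\ge y\|u\|^2$ and $\tilde j\ge y\|\tilde u\|^2$. The Wronskian $W'$ of $u$ and $\tilde u$ is constant on the cuts $n-\ell+1,\dots,n$. Summing it over the first $\ell-1$ of these gives $(\ell-1)|W'|\le2a_*\|u\|\|\tilde u\|$. Hence
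\[
\rho(M_n^-,\tilde M_n^-)\le\frac{|M_n^--\tilde M_n^-|}{2(\im M_n^-\im\tilde M_n^-)^{1/2}}=\frac{|W'|}{2(j\tilde j)^{1/2}}\le\frac{a_*}{y(\ell-1)} .\qedhere
\]
\end{proof}

\subsection{Quiet cuts}

Put
\[
\eps=\exp(-C_2/\delta),\qquad K=\lceil\eps^{-4}\rceil,\qquad y_\ell=\frac{2a_*}{\eps\ell}.
\]
The constant $C_2$ depends only on $\Aa$ and is taken large enough for the next two lemmas. Let $\ell_*$ be the least power of two with $y_{\ell_*}\le1$. For $\ell\ge\ell_*$, we call a cut $n$ of a word \emph{$\ell$-quiet} if
\[
|\{x\in A:\ r_n(x+iy_\ell)\le2\eps\}|\ge\tfrac23\delta .
\]

At an $\ell$-quiet cut, the last $\ell$ letters determine the next one.

\begin{lemma}\label{lempredict}
Let $n$ and $n'$ be $\ell$-quiet cuts of words $w$ and $w'$. Suppose that each cut is preceded by at least $\ell$ letters and followed by at least one. If the $\ell$ letters preceding the two cuts agree, then so do the next letters.
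\end{lemma}

\begin{proof}
Write $M,M'$ for the right Weyl functions at the two cuts. By Lemma~\ref{lemmemory}, the left Weyl functions have $\rho$-distance at most $\eps$ on the line $\im z=y_\ell$. Hence $\rho(M,M')\le5\eps$ on $X+iy_\ell$, for a set $X\subset A$ with $|X|\ge\delta/3$. The analytic function
\[
h=\frac12\Big(\frac{M-i}{M+i}-\frac{M'-i}{M'+i}\Big)
\]
thus satisfies $|h|\le1$ on $\CC_+$ and $|h|\le5\eps$ on $X+iy_\ell$.

Fix a large $Y\ge2$ depending only on $\Aa$. In the half-plane $\im z>y_\ell$, the set $X+iy_\ell$ has harmonic measure at least $c\delta$ as seen from $iY$. Since $\log|h|$ is subharmonic,
\begin{equation}\label{twoconst}
|h(iY)|\le(5\eps)^{c\delta}\le 5^ce^{-cC_2}.
\end{equation}

On the other hand, let $(a,b)$ and $(a',b')$ be the next letters. The two cuts carry the same weight $a_n$, and \eqref{rec} gives
\[
-a_n/M(iY)=iY-b+ia^2/Y+O(Y^{-2}),
\]
and likewise for $M'$. Suppose that $(a,b)\ne(a',b')$. As $\Aa$ is finite, the two right hand sides differ by at least $c/Y$ if $Y$ was chosen large enough. Since $|M(iY)|$ and $|M'(iY)|$ are comparable to $1/Y$, it follows that $|h(iY)|$ is bounded below by a positive constant depending only on $\Aa$. This contradicts \eqref{twoconst} for large $C_2$.
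\end{proof}

The next lemma is the central estimate.

\begin{lemma}\label{lemscales}
Let $w$ be transparent and let $o$ be a cut of $w$. Let $\ell_1,\ell_2,\dots$ be integers with $\ell_1\ge\ell_*$ and $\ell_{k+1}\ge2\ell_k$. Then for all but at most $K$ indices $k$, every cut $n$ of $w$ with $\ell_k\le|n-o|\le8\ell_{k+1}$ is $\ell_k$-quiet.
\end{lemma}

\begin{proof}
We show that the cuts $n>o$ account for at most $K/2$ exceptional indices. The cuts $n<o$ are treated in the same way, after reversing the order of the sites. We may assume that $o$ is less than the length $L$ of $w$. Put
\[
f=\frac{M_o^+-i}{M_o^++i},
\]
and let $P_y$ be the Poisson kernel of $\CC_+$.

\medskip\noindent\emph{Step 1: an $L^2$ bound.}
Take the Jacobi matrix on the sites $o+1,\dots,L+1$, replace $b_{o+1}$ by $b_{o+1}-ia_o$, and let $G(k,l;z)$ be the Green function of the resulting symmetric, dissipative matrix. We normalize $u^+$ by $u^+(k)=G(k,o+1;z)$ for $k>o$. By \eqref{rec}, $1/u^+(o+1)=a_o/M_o^+-ia_o$. Therefore
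\begin{equation}\label{norm}
f+1=-2ia_ou^+(o+1),\qquad j_o^+=\frac{1-|f|^2}{4a_o}.
\end{equation}
The resolvent identity gives $\im G(k,k)\ge a_o|G(k,o+1)|^2$. Moreover, $G(k,k;\cdot)$ is the Cauchy transform of a probability measure. Hence
\begin{equation}\label{L2}
\int_\RR|u^+(k;x+iy)|^2dx\le\pi/a_o\qquad(k>o,\ y>0).
\end{equation}
In particular, $e(y):=\int_\RR|f(x+iy)+1|^2dx\le4\pi a_*$. For $0<y'<y$, the Poisson formula and Fubini's theorem give
\begin{equation}\label{variance}
\iint|f(s+iy')-f(x+iy)|^2P_{y-y'}(x-s)\,ds\,dx=e(y')-e(y).
\end{equation}
Thus $e$ is nonincreasing.

\medskip\noindent\emph{Step 2: $f$ stays away from the unit circle.}
We claim that, for every $y\in(0,1]$,
\begin{equation}\label{sigma}
|\{x\in A:\ 1-|f(x+iy)|\ge c\delta^{73}\}|\ge\tfrac56\delta .
\end{equation}
Let $v$ be the part of $w$ to the right of $o$. For real $E\in I$ the current $j^+=j_n^+$ is constant, and
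\[
\frac{\im M_n^+}{1+|M_n^+|^2}=\frac{j^+}{a_n(|u^+(n)|^2+|u^+(n+1)|^2)} .
\]
At $n=L$ this quantity is at least $c$. Comparing $n=o$ with $n=L$, we obtain
\[
1-|f(E)|\ge\frac{\im M_o^+}{1+|M_o^+|^2}\ge c\,\|T_v(E)\|^{-2}.
\]
As $v$ is not opaque, $\log\|T_v\|\le36\Gamma$ on a set $A'\subset A$ with $|A'|\ge\frac{11}{12}\delta$. So $1-|f|\ge c\delta^{72}$ on $A'$.

Divide $\RR$ into intervals $\Delta$ of length $y$. Those with $|A'\cap\Delta|<\delta y/(12(|I|+2))$ cover a part of $A'$ of measure at most $\delta/12$. For $x$ in any other $\Delta$, superharmonicity of $1-|f|$ gives
\[
1-|f(x+iy)|\ge c\delta^{72}\,\frac{|A'\cap\Delta|}{2\pi y}\ge c'\delta^{73}.
\]
This proves \eqref{sigma}.

\medskip\noindent\emph{Step 3: a small increment of $e$ forces quiet cuts.}
Let $\ell_*\le\ell\le\ell'$, $y=y_\ell$ and $y'=\eps^3/\ell'$. We claim that if
\begin{equation}\label{stable}
e(y')-e(y)\le\eps^3,
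\end{equation}
then every cut $n$ with $\ell\le n-o\le\ell'$ is $\ell$-quiet.

Fix $z=x+iy$ and put $\sigma=1-|f(z)|$. For $\zeta\in\CC_+$, restart the left recursion at the cut $o$ from the constant value $1/\overline{M_o^+(z)}$. This gives analytic functions $\hat M_n^-(\zeta)$ and reflection coefficients $\hat r_n(\zeta)$ for $n\ge o$, with
\[
\hat r_o(\zeta)=\frac{|f(\zeta)-f(z)|}{|1-\overline{f(z)}f(\zeta)|}\le\frac{|f(\zeta)-f(z)|}{\sigma}.
\]
By \eqref{norm},
\[
\frac{1-\hat r_o(\zeta)^2}{j_o^+(\zeta)}=\frac{4a_o(1-|f(z)|^2)}{|1-\overline{f(z)}f(\zeta)|^2}\le\frac{8a_o}\sigma .
\]
The left current increases with $n$, so \eqref{refl} gives $1-\hat r_n^2\ge(1-\hat r_o^2)\,j_n^+/j_o^+$. Let $S(\zeta)=\sum|u^+(k;\zeta)|^2$, summed over $o<k\le\min(o+\ell',L)$. Using \eqref{current}, we find for $\im\zeta=y'$ and $o\le n\le o+\ell'$ that
\begin{equation}\label{low}
\hat r_n(\zeta)^2\le\sigma^{-2}\big(|f(\zeta)-f(z)|^2+8a_oy'S(\zeta)\big).
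\end{equation}

To pass from the height $y'$ to the height $y$, map $\CC_+$ conformally onto the unit disc so that $M_n^+(z)$ goes to $0$. The images $F_1(\zeta)$ of $M_n^+(\zeta)$ and $F_2(\zeta)$ of $1/\overline{\hat M_n^-(\zeta)}$ are bounded harmonic functions. They satisfy $|F_1-F_2|\le2\hat r_n$ everywhere, and $|F_1-F_2|=\hat r_n$ at $\zeta=z$. The Poisson formula, Jensen's inequality and \eqref{low} now give $\hat r_n(z)^2\le4\sigma^{-2}Q(x)$, where
\[
Q(x)=\int\big(|f(s+iy')-f(x+iy)|^2+8a_oy'S(s+iy')\big)P_{y-y'}(x-s)\,ds .
\]
By \eqref{L2}, \eqref{variance} and \eqref{stable}, we have $\int Q\,dx\le(1+8\pi)\eps^3$. Hence $Q\le162\,\eps^3/\delta$ outside a set of measure $\delta/6$. Together with \eqref{sigma}, this shows that
\[
\hat r_n(z)^2\le C\eps^3\delta^{-147}\le\eps^2
\]
for $x$ in a subset of $A$ of measure at least $\frac23\delta$, provided that $C_2$ is large. If $n-o\ge\ell$, Lemma~\ref{lemmemory} gives $\rho(\hat M_n^-(z),M_n^-(z))\le\eps$. So $r_n(z)\le2\eps$ for these $x$, as claimed.

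\medskip\noindent\emph{Step 4: counting the increments.}
Apply Step 3 with $\ell=\ell_k$ and $\ell'=8\ell_{k+1}$. Since $\ell_{k+1}\ge2\ell_k$, each positive number lies in at most $C\log(1/\eps)$ of the intervals $(\eps^3/(8\ell_{k+1}),\,y_{\ell_k})$. The increments of the monotone function $e$ over these intervals therefore sum to at most $C\log(1/\eps)$. Thus \eqref{stable} fails for at most $C\eps^{-3}\log(1/\eps)$ indices. This is at most $K/2$ if $C_2$ is large.
\end{proof}

\subsection{The number of transparent words}

Put $K_1=3^{K+5}\ell_*(2+\log|\Aa|/\log2)$, so that $K_1\le\exp_2(C/\delta)$.

\begin{proposi}\label{propcount}
For every $L\ge2$ there are at most $L^{K_1}$ transparent words of length $L$.
\end{proposi}

\begin{proof}
Let $w$ be such a word, and let $\Lambda$ be the least power of two with $\Lambda\ge\max(L,\ell_*)$. Consider the dyadic intervals $\Delta=[i\ell,(i+1)\ell)\subset[0,\Lambda)$, where $\ell\ge\ell_*$ is a power of two. Call $\Delta$ \emph{calm} if $i\ge1$ and all cuts in $\Delta\cap[0,L)$ are $\ell$-quiet. Let $\Tt$ be the set of those $\Delta$ for which neither $\Delta$ nor any larger dyadic interval containing it is calm. This is a tree with root $[0,\Lambda)$.

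We first show that $\Tt$ contains at most $m:=3^{K+5}$ intervals of any given length $\ell$. Let $X_0\subset[0,L)$ be the set of their left endpoints. As long as $|X_s|\ge9$, cut the convex hull of $X_s$ into three equal parts, and let $X_{s+1}$ consist of the points in a most populated part. Let $o$ be a point of the last set obtained. The diameters $d_s$ of the sets $X_s$ satisfy $d_{s+1}\le d_s/3$.

Suppose that $|X_s|\ge9$, so that $d_s\ge8\ell$. Let $\lambda_s$ be the power of two with $4\lambda_s\le d_s<8\lambda_s$. The numbers $\lambda_s$ are distinct and lie between $\ell$ and $\Lambda$. Choose $x_s\in X_s$ with $|x_s-o|\ge d_s/2$. Then
\[
2\lambda_s\le|x_s-o|<8\lambda_s .
\]
The dyadic interval of length $\lambda_s$ that contains $x_s$ is not calm, which leaves two possibilities.
\begin{itemize}
\item It is $[0,\lambda_s)$. Then $2\lambda_s\le o<9\lambda_s$, which holds for at most three values of $s$.
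\item It contains a cut $n$ that is not $\lambda_s$-quiet. Then $\lambda_s\le|n-o|\le16\lambda_s$. By Lemma~\ref{lemscales} with $\ell_k=2^{k-1}\ell_*$, this holds for at most $K$ values of $s$.
\end{itemize}
So the construction stops after at most $K+3$ steps. Since $|X_{s+1}|\ge|X_s|/3$, we get $|X_0|\le9\cdot3^{K+3}=m$.

Next we show that $w$ is determined by $\Tt$ together with the letters that follow the cuts in the intervals of $\Tt$ of length $\ell_*$. Every other cut $n<L$ lies in a calm interval whose parent belongs to $\Tt$. The length $\ell$ of this interval can be read off from $\Tt$, the cut $n$ is $\ell$-quiet, and $n\ge\ell$. By Lemma~\ref{lempredict} and induction on $n$, two words with the same data coincide.

Finally, $\Tt$ has at most $\log L/\log2$ levels below its root. Given one level, there are at most $2^{2m}$ choices for the next. So there are at most $L^{2m}$ trees, and at most $|\Aa|^{m\ell_*}$ choices of letters for each of them. The product is at most $L^{K_1}$.
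\end{proof}

\subsection{Completion of the proof}

Suppose that \eqref{decay} fails on a set of measure greater than $\delta$, and let $A$ be a subset of measure $\delta$. Put
\[
D=\lceil4K_1/\kappa\rceil,\qquad m=KD,\qquad L_k=L_-^{D^k}\quad(k\ge1).
\]
Then $L_1\ge2^D\ge\ell_*$. We choose $C_\kappa$ so that $D^{m+1}\le\exp_3(C_\kappa/\delta)$ for all $\delta\le1$. Then $L_{m+1}\le L_+$.

Consider the $N$ windows of length $L_{m+1}$. Apply Lemma~\ref{lemwindows} with $R=N/L_+^2\ge1$. It shows that the proportion of windows that are not transparent is at most $3L_{m+1}/L_+^2\le3/L_+$.

Call a transparent window \emph{$k$-regular} if all its cuts $n$ with $L_k\le n\le L_{k+1}$ are $L_k$-quiet. By Lemma~\ref{lemscales} with $o=0$, a transparent window is $k$-regular for all but $K$ of the indices $k\in\{1,\dots,m\}$. We can therefore fix $k$ such that the proportion of windows that are transparent but not $k$-regular is at most $K/m=1/D$.

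We now count the prefixes of length $L_{k+1}$ in each of the three classes of windows. For a $k$-regular window this prefix is determined by its first $L_k$ letters, by Lemma~\ref{lempredict}. By Proposition~\ref{propcount}, these windows have at most $L_k^{K_1}$ different prefixes. The other transparent windows have at most $L_{k+1}^{K_1}$, and the remaining windows have at most $|\Aa|^{L_{k+1}}$. Conditioning on the class gives
\begin{align*}
H_N(L_{k+1})&\le\log3+K_1\log L_k+\frac{K_1}{D}\log L_{k+1}+\frac{3}{L_+}L_{k+1}\log|\Aa|\\
&\le\frac\kappa2\log L_{k+1}+\log(3|\Aa|^3).
\end{align*}
But $\frac\kappa2\log L_{k+1}\ge\frac\kappa2D^2\log2>K_1>\log(3|\Aa|^3)$. Hence $H_N(L_{k+1})<\kappa\log L_{k+1}$, contradicting \eqref{ent}. Theorem~\ref{thm1} is proved. \qed

\section{Square-summable solutions: proof of Theorem~\ref{thm2}}\label{sec4}

The exceptional sets in Theorem~\ref{thm1} shrink extremely slowly with $N$. This is enough, because the decay obtained at one site persists over an extremely long range of later sites.

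\medskip\noindent\emph{Proof of (a).}
For $E\notin I$ the Weyl solution decays exponentially by the Combes--Thomas bound, see \cite[Theorem~2.1(b)]{JNS}. So let $E\in I$.

By Lemma~\ref{lemweak}, the set where $\|\Psi_n\|>n^3\|\Psi_l\|$ has measure at most $Cn^{-3}$ for each $l<n$. These bounds are summable over all pairs $l<n$. By the Borel--Cantelli lemma, for almost every $E\in I$ and all large $n$,
\begin{equation}\label{persist}
\|\Psi_n(E)\|\le n^3\min_{0\le l\le n}\|\Psi_l(E)\| .
\end{equation}

Since $H_N\le\log N$, condition \eqref{ent} forces $L_+\le N^{1/\kappa}$. Replace $L_+$ by $\lfloor L_+^{\kappa/4}\rfloor$. Then, for large $N$, we have $L_+\le N^{1/4}$ and $\log L_+\ge\frac\kappa8(\log_kN)\log L_-$. Theorem~\ref{thm1} thus applies with $\delta_N=2C_\kappa/\log_{k+3}N$. It shows that
\begin{equation}\label{sqrt}
\|\Psi_N\|\le e^{-\sqrt N}\|\Psi_0\|
\end{equation}
on $I$, outside a set of measure $\delta_N$.

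Fix $p\in\NN$, choose $N_1$ large, and put $N_{j+1}=\lfloor\exp(N_j^{1/(4p)})\rfloor$. Then $N_{j+2}\ge\exp N_j$, so $\log_{k+3}N_j\ge j^2$ for large $j$. Hence $\sum_j\delta_{N_j}<\infty$. For almost every $E\in I$, \eqref{sqrt} therefore holds at $N=N_j$ for all large $j$. If $N_j\le n\le N_{j+1}$, then $\sqrt{N_j}\ge(\log n)^{2p}$, and \eqref{persist} gives
\[
\|\Psi_n\|\le n^3\exp(-(\log n)^{2p})\,\|\Psi_0\| .
\]
Intersecting these sets of full measure over $p\in\NN$ proves (a).

\medskip\noindent\emph{Proof of (b).}
This is the usual spectral averaging argument \cite{SW,KMP}. Let $\nu_t$ be the spectral measure of $J_t$ for the cyclic vector $e_1$. The average $\int\nu_t\,dt$ is Lebesgue measure. So, for almost every $t$, the measure $\nu_t$ is carried by the set of energies in (a).

For $\nu_t$-almost every $E$, the solution that obeys the boundary condition of $J_t$ is polynomially bounded. Its Wronskian with $\psi(\cdot,E)$ is constant and tends to zero. It is therefore a multiple of $\psi(\cdot,E)$ on $\NN$, and $E$ is an eigenvalue. Thus $\nu_t$ is pure point. Every eigenvalue is an atom of $\nu_t$, so every eigenfunction is of this form. \qed

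\section{The need for a long range of scales}\label{sec5}

The factor $\log_kN$ in \eqref{range} grows very slowly, but it cannot be replaced by a constant, however large. The reason is the one behind the sparse potentials of \cite{Pearson,SS}.

\begin{ex}
Let $N_0=0$, $N_1=4$ and $N_j=2^{jN_{j-1}}$ for $j\ge2$. We call $(N_{j-1},N_j]$ the $j$-th block. Let $a_n=1$ and fix $g\ne0$. On the $j$-th block put $b_n=g$ if $2^j$ divides $n$, and $b_n=0$ otherwise.

For large $N$, at least a third of $[1,N]$ lies in a single block $j$, where $j\to\infty$ and $2^j=o(N)$. Windows of length $2^{j+1}$ in this block have no period less than $2^j$. By \eqref{aper} and monotonicity,
\[
H_N(L)\ge\tfrac14\log\big((2^j-1)/2\big)\qquad\text{for all } L\ge2^{j+1}.
\]
So for every fixed $r\in\NN$ and all large $N$, condition \eqref{ent} holds with $\kappa=1/(8r)$, $L_-=2^{j+1}$ and $L_+=L_-^r$.

Now let $E=2\cos\theta\in(-2,2)$. In a basis depending only on $E$, the transfer matrix over one period of the $j$-th block is $SR(2^j\theta)$. Here $R(\vartheta)$ is the rotation by $\vartheta$, and $S\in SL(2,\RR)$ does not depend on $j$. The trace of $SR(\vartheta)$ changes sign under $\vartheta\mapsto\vartheta+\pi$, so it vanishes for some $\vartheta$. For almost every $\theta$ the sequence $2^j\theta$ is dense modulo $2\pi$. Hence $|\operatorname{tr}SR(2^j\theta)|\le1$ for infinitely many $j$.

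On these blocks all transfer matrices are bounded by a constant depending only on $E$ and $g$. Every solution with $\|U_0\|=1$ therefore satisfies, along these $j$,
\[
\sum_{n\le N_j}\|U_n\|^2\ge c(E)\,(N_j-N_{j-1})\,C^{-N_{j-1}}\to\infty .
\]
So there is no square-summable solution for almost every $E\in(-2,2)$. By spectral averaging, $J_t$ has no eigenvalues in $(-2,2)$ for almost every $t$. This interval lies in the spectrum, because $b$ has arbitrarily long runs of zeros. By \cite{Remling} the spectrum there is purely singular continuous for these $t$.
\end{ex}

\section{Jacobi matrices with arithmetic coefficients}\label{sec6}

Let $s$ be a finitely valued sequence, and let $\omega_n=F(s(n))$, where $F$ is an injective map from the values of $s$ into $(0,\infty)\times\RR$. The main case is the discrete Schr\"odinger operator with $a_n=1$ and $b_n=g\,s(n)$, for an arbitrary coupling constant $g\neq0$.

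\begin{theo}\label{thm3}
Let $s$ be one of the following:
\begin{itemize}
\item[(i)] the M\"obius function $\mu$, or the indicator function $\mu^2$ of the squarefree numbers;
\item[(ii)] the indicator function of the primes;
\item[(iii)] the Liouville function $\lambda$;
\item[(iv)] any finitely valued sequence in which, for some $r$, no word occurs $r$ times in immediate succession.
\end{itemize}
Then:

(a) For almost every $t$ the spectrum of $J_t$ is pure point, and its eigenfunctions are $O(\exp(-(\log n)^p))$ for every $p$.

(b) In cases (i), (iii) and (iv), for every $\delta>0$ there is $\gamma>0$ such that, for all large $N$, one has $\|\Psi_N\|\le e^{-\gamma N}\|\Psi_0\|$ on $I$ outside a set of measure $\delta$.
\end{theo}

The bound in (b) implies $\|T_{\omega_1\cdots\omega_N}\|\ge e^{\gamma N}$. For $s=\mu$ it therefore gives, in particular, the almost everywhere positivity of the upper Lyapunov exponent proved in \cite{Bourgain}.

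\begin{proof}
We show that there are $\kappa$ and $L_0$ such that, for all large $N$, condition \eqref{ent} holds
\begin{itemize}
\item for $L_0\le L\le\log N$ in cases (i), (iii) and (iv);
\item for $\log N\le L\le N$ in case (ii).
\end{itemize}
In both situations \eqref{range} holds with $k=3$, so (a) follows from Theorem~\ref{thm2}. Part (b) follows from Theorem~\ref{thm1}, with $L_-=L_0$ and a large fixed $L_+$.

\medskip\noindent\emph{Cases (i) and (ii).}
Let $P=\lfloor(L/4)^{1/3}\rfloor$, and suppose that a window of length $L$ has a period $p\le P$. Let $q$ be a prime factor of $p+1$. Then $q\nmid p$ and $pq^2\le L$. So every residue class modulo $p$ has a representative in the window that is divisible by $q^2$. The sequence $s$ vanishes at these representatives, and hence on the whole window.

By \eqref{aper}, it remains to show that a fixed positive proportion of the windows contain a point where $s\ne0$. In case (i) this holds because the squarefree numbers have density $6/\pi^2$.

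In case (ii) it suffices to consider $L=\lceil\log N\rceil$. Let $Z_n$ be the number of primes in $(n,n+L]$. Chebyshev's bounds show that $\sum_{n<N}Z_n$ is comparable to $N$. We use the sieve bound \cite[Theorem~3.11]{HR}
\[
|\{p\le2N:\ p\text{ and }p+h\text{ prime}\}|\le C\frac{h}{\varphi(h)}\frac{N}{(\log N)^2},\qquad h\ge1,
\]
where $\varphi$ is Euler's function. Since $\sum_{h\le L}h/\varphi(h)\le CL$, it gives $\sum_{n<N}Z_n^2\le CN$. By the Cauchy--Schwarz inequality, $Z_n>0$ for at least $cN$ values of $n<N$.

\medskip\noindent\emph{Case (iii).}
We use the theorem of Matom\"aki and Radziwi{\l}{\l} \cite[Theorem~1]{MR}. It states that, with absolute constants $C$ and $C'$, for $2\le h\le X$ and $\eta>0$,
\[
\Big|\frac1h\sum_{x\le j\le x+h}\lambda(j)-\frac1X\sum_{X\le j\le2X}\lambda(j)\Big|\le\eta+C'\frac{\log\log h}{\log h}
\]
for all integers $x\in[X,2X]$ with at most
\[
CX\eta^{-2}\big((\log h)^{1/3}h^{-\eta/25}+(\log X)^{-1/50}\big)
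\]
exceptions. Take $\eta=1/4$. The long average tends to zero by the prime number theorem. So, for large $h$ and $X$, the function $\lambda$ is constant on $[x,x+h]$ for at most $CX(h^{-1/200}+(\log X)^{-1/50})$ integers $x\in[X,2X]$.

Let $L_0\le L\le\log N$, $P=\lfloor L^{1/300}\rfloor$ and $h=\lfloor L/P\rfloor-1$. Suppose that $N/2\le n<N-P$ and that $\lambda$ has a period $p\le P$ on $(n,n+L]$. Since $\lambda(pj)=\lambda(p)\lambda(j)$, the function $\lambda$ is constant on $[x,x+h]$, where $x=\lfloor n/p\rfloor+1$. This $x$ lies in $[X,2X]$ for $X=N/(2p)$, and it arises from at most $p$ values of $n$. Summing over $p\le P$, we find that the number of such $n$ is at most
\[
CNP\big(h^{-1/200}+(\log N)^{-1/50}\big).
\]
This is at most $N/12$ if $L_0$ and $N$ are large. Thus at least $N/4$ windows have no period $\le P$, and \eqref{aper} applies.

\medskip\noindent\emph{Case (iv).}
No window of length $L$ has a period $\le L/r$, so \eqref{aper} applies with $\theta=1$ and $P=\lfloor L/r\rfloor$.
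\end{proof}

\noindent\textbf{Problem.} Theorem~\ref{thm3} gives exponential decay of the Weyl solution in measure, but at almost every fixed energy it gives only the bounds in (a). Do the eigenfunctions for the M\"obius and Liouville potentials decay exponentially, for almost every boundary condition?

\end{document}
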